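\documentclass[10pt,a4paper]{amsart}

\begin{document}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{defi}[lemma]{Definition}

\title[Haagerup inequalities in nonpositive curvature]{Haagerup inequalities for nonpositively curved groups and quantitative property A}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We bound the Haagerup constant of a CAT(0) group in terms of a quantitative form of property A, with no hypothesis on its asymptotic dimension. Linear property A gives property (RD); this case contains Valette's conjecture. Every CAT(0) group has quadratic property A. For groups acting on Hadamard manifolds, any exponent smaller than two gives a stretched exponential Haagerup inequality, and return probabilities always satisfy a lower bound of exponent $1/3$, up to a logarithm.
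\end{abstract}
\maketitle

Throughout, $\Gamma$ is a discrete group acting properly, cocompactly and by isometries on a proper CAT(0) space $X$, and $o\in X$ is a base point. For $f\in{\bf C}\Gamma$, write $\|f\|_*$ for the norm of left convolution by $f$ on $\ell^2(\Gamma)$. The {\it Haagerup constant} $C(R)$ is the least number such that
$$\|f\|_*\leq C(R)\|f\|_2$$
whenever $f$ is supported in one of the sets $S_p(R)=\{\gamma : d(p,\gamma p)\leq R\}$, $p\in X$. It grows at most exponentially, and $\Gamma$ has {\it property (RD)} exactly when it grows at most polynomially.

The first inequality of this kind is Haagerup's, for free groups \cite{Haagerup}. Hyperbolic groups were treated by Jolissaint \cite{Jolissaint} and de la Harpe \cite{Harpe}. In higher rank, property (RD) was obtained for $\tilde A_2$ buildings by Ramagge, Robertson and Steger \cite{RRS}, for cocompact lattices in $SL_3({\bf R})$ and $SL_3({\bf C})$ by Lafforgue \cite{Lafforgue}, and for products of spaces of type $A_2$ with hyperbolic spaces by Chatterji \cite{Chatterji}. Valette conjectured it for all symmetric spaces and affine buildings \cite{Valette}, and one may ask whether it holds for every $X$. The main motivation is Lafforgue's work on the Baum-Connes conjecture \cite{Lafforgue2}.

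The work closest to ours is that of Ma, Tiwari and Yu \cite{MTY}. When $X$ has finite asymptotic Assouad-Nagata dimension, they prove that
$$\log C(R)=O\big(R\sqrt{\log\log R/\log R}\big),$$
and they deduce the Baum-Connes conjecture for $\Gamma$.

We replace the dimension by a function that is finite for every $X$. An {\it $r$-partition} of $X$ is a $1/r$-Lipschitz map $\xi=(\xi_i)$ from $X$ to the unit vectors with nonnegative coordinates in some $\ell^2(I)$. Its {\it mesh} is the supremum of the diameters of the sets $\{\xi_i>0\}$. Let $b(R)$ be the least integer $b\geq1$ such that, for every $r\in[1,R]$, there is an $r$-partition of mesh at most $br$. This quantifies Yu's property A \cite{Yu} in the manner of Tessera \cite{Tessera}. We will see that $b(R)=O(R)$ always holds.

\begin{thm}\label{general}
There is a constant $c$ such that, for all $R\geq2$,
$$\log C(R)\leq c\,b(2R)^{22}\log R.$$
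In particular, $\Gamma$ has property (RD) if $b$ is bounded.
\end{thm}

For manifolds, a different argument gives a stretched exponential inequality as soon as the universal bound $b(R)=O(R)$ is improved by a power. It also gives a statement with no hypothesis on $b$.

\begin{thm}\label{manifold}
Suppose that $X$ is a Hadamard manifold.

1) There is a constant $c\geq1$ such that, for all $R\geq2$,
$$\log C(R)\leq c\sqrt{R\,b(cR)}\,\log R.$$

2) For every finitely supported symmetric probability measure $\mu$ on $\Gamma$ there is a constant $c$ such that, for all $n\geq2$,
$$\mu^{*2n}(1)\geq\|\mu\|_*^{2n}\exp\big(-c\,n^{1/3}(\log n)^{2/3}\big).$$
\end{thm}

\begin{cor}\label{dimension}
If $X$ has finite asymptotic Assouad-Nagata dimension, then $\Gamma$ has property (RD). This applies when $X$ is a finite product of symmetric spaces of nonpositive curvature and locally finite affine buildings.
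\end{cor}

\begin{cor}\label{BC}
The Baum-Connes conjecture without coefficients holds for $\Gamma$ if $b(R)=O(R^{1/23})$. It also holds if $X$ is a Hadamard manifold and $b(R)=O(R^{\beta})$ for some $\beta<1$.
\end{cor}

These results fall short of property (RD) for all CAT(0) groups, which we have not been able to prove. With only the universal bound on $b$, our estimates for $C(R)$ are no better than the trivial one. We also know of no CAT(0) group whose asymptotic Assouad-Nagata dimension is infinite, so we have no example separating our hypotheses from that of \cite{MTY}.

As in \cite{MTY}, we attach to a path in $\Gamma$ a center in $X$, obtained by averaging its points. The paths whose center lies in a given ball define an operator, which we bound above by the Haagerup constant at a smaller scale. It then remains to find a ball that captures many paths. For Theorem \ref{general} we minimize energy plus variance. For Theorem \ref{manifold} we minimize energy plus the logarithm of the volume, and then use analytic continuation in time to avoid waiting for the resulting Markov chain to mix.

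\section{Partitions of unity.}

By properness and cocompactness there is $c_0\geq1$ such that
\begin{equation}\label{growth}
\sharp\{\gamma\in\Gamma: d(x,\gamma y)\leq R\}\leq e^{c_0R}\qquad(x,y\in X,\ R\geq1).
\end{equation}
In particular $\log C(R)\leq c_0R$ for $R\geq 1$.

Property A for CAT(0) groups is proved in \cite{Iso}. We need the following quantitative statement.

\begin{lemma}\label{universal}
We have $b(R)=O(R)$.
\end{lemma}
\begin{proof}
Choose $D$ such that every point of $X$ is within $D-1$ of $\Gamma o$. Let $\eta(x)\in\ell^2(\Gamma)$ be the normalization of the vector $\big((D-d(x,\gamma o))_+\big)_\gamma$. By (\ref{growth}), the map $\eta$ is $\Lambda$-Lipschitz for some $\Lambda$.

Fix integers $N>m\geq2$. For $x$ with $d(o,x)\leq DN$, define random elements $\gamma_N,\dots,\gamma_m$ as follows. Put $\gamma_N=1$. Given $\gamma_n$, let $y$ be the point at fraction $2/n$ of the geodesic from $\gamma_no$ to $x$, and let $\gamma_{n-1}=\gamma$ with probability $\eta_\gamma(y)^2$. Since $(1-2/n)Dn+D=D(n-1)$, we have $d(\gamma_no,x)\leq Dn$ for all $n$.

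Call $\sum\sqrt{PP'}$ the affinity of two probability vectors $P,P'$. For fixed $\gamma_n$, replacing $x$ by $x'$ moves $y$ by at most $2d(x,x')/n$, by convexity of the metric. The two laws of $\gamma_{n-1}$ therefore have affinity at least $1-2\Lambda^2d(x,x')^2/n^2$. Summing out one variable at a time, we see that the two laws of the whole sequence have affinity at least
$$\prod_{n>m}\big(1-2\Lambda^2d(x,x')^2/n^2\big)_+\geq1-2\Lambda^2d(x,x')^2/m.$$
By the Cauchy-Schwarz inequality, passing to the laws of $\gamma_m$ does not decrease the affinity. Hence, if $\xi^N(x)$ is the square root of the law of $\gamma_m$, then
$$\|\xi^N(x)-\xi^N(x')\|^2\leq4\Lambda^2d(x,x')^2/m.$$
The vector $\xi^N(x)$ is supported in the finite set $\{\gamma:d(\gamma o,x)\leq Dm\}$, so we may let $N\to\infty$ along an ultrafilter. With $m=\lceil4\Lambda^2r^2\rceil+2$, we obtain an $r$-partition of mesh at most $2Dm=O(r^2)$.
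\end{proof}

The next lemma is standard.

\begin{lemma}\label{covers}
Let $(U_i)$ be a cover of $X$ by sets of diameter at most $D$. Suppose that every point lies in at most $N$ of them, and that every open ball of radius $s$ lies in one of them. Then there is an $r$-partition of mesh at most $D$, with $r=s/(6\log(N+1))$.
\end{lemma}
\begin{proof}
Put $\theta=\log(N+1)/s$ and
$$\varphi_i(x)=\exp\big(\theta\min\{s,d(x,X\setminus U_i)\}\big)-1.$$
Then $\|\varphi(x)\|\geq N$. At most $2N$ coordinates of $\varphi(x)-\varphi(y)$ are nonzero, so
$$\|\varphi(x)-\varphi(y)\|\leq(e^{\theta d(x,y)}-1)(\|\varphi(x)\|+\sqrt{2N})\leq3(e^{\theta d(x,y)}-1)\|\varphi(x)\|.$$
Thus $\xi=\varphi/\|\varphi\|$ satisfies $\|\xi(x)-\xi(y)\|\leq6(e^{\theta d(x,y)}-1)$. Since $X$ is geodesic, $\xi$ is $6\theta$-Lipschitz.
\end{proof}

\begin{defi}
An {\it invariant kernel} is a matrix $A(a,a')=f(a^{-1}a')$ indexed by $\Gamma$, with nonnegative entries, which defines a bounded operator on $\ell^2(\Gamma)$. Its operator norm is $\|A\|=\|f\|_*$, and we put $\|A\|_2=\|f\|_2$.

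We call $A$ an {\it $R$-kernel} if moreover it is symmetric, $\|A\|=1$, and $f$ is supported in $S_o(R)$. A {\it state} is a finitely supported unit vector $g\geq0$ in $\ell^2(\Gamma)$. Given an $R$-kernel $A$, the {\it energy} of $g$ is $e(g)=1-\langle g,Ag\rangle$.
\end{defi}

\begin{rem}\label{reduction}
Replacing $f$ by $\gamma\mapsto|f(\gamma)|+|f(\gamma^{-1})|$ does not decrease $\|f\|_*$ and at most doubles $\|f\|_2$. So if every $R$-kernel, for every choice of $o$, satisfies $\|A\|_2\geq1/M$, then $C(R)\leq2M$. Our estimates for $R$-kernels will not depend on $o$.
\end{rem}

We now record a form of operator norm localization (compare \cite{CTWY}).

\begin{lemma}\label{cut}
Let $A$ be an $R$-kernel and $\xi$ an $r$-partition of mesh at most $\rho$.

1) Let $g$ be a state and $G$ a map from its support to $X$. Put
$${\mathcal D}(G)=\sum_{a,a'}g(a)A(a,a')g(a')\,d(G(a),G(a'))^2.$$
Write the nonzero vectors $g\cdot(\xi_i\circ G)$ as $\sqrt{w_i}\,g_i$, where the $g_i$ are states. Then $\sum w_i=1$ and
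$$\sum_iw_ie(g_i)\leq e(g)+\frac{{\mathcal D}(G)}{2r^2}.$$

2) There is a state of energy at most $R^2/r^2$ whose support $W$ satisfies ${\rm diam}(Wo)\leq\rho$.
\end{lemma}
\begin{proof}
For 1), note that
$$\sum_iw_i\langle g_i,Ag_i\rangle=\sum_{a,a'}g(a)A(a,a')g(a')\langle\xi(G(a)),\xi(G(a'))\rangle$$
and that $\langle\xi(x),\xi(y)\rangle\geq1-d(x,y)^2/2r^2$.

For 2), since $A$ is symmetric with nonnegative entries and has norm one, there is a state $g$ with $e(g)<R^2/2r^2$. Apply 1) with $G(a)=ao$, for which ${\mathcal D}(G)\leq R^2$.
\end{proof}

\section{Paths whose center lies in a ball.}

Lemma 2.2 of \cite{MTY} estimates the paths that carry one prescribed label. The following lemma lets the label range over a ball. The loss is a Haagerup constant, rather than the volume of the ball.

\begin{lemma}\label{ball}
Let $A_1,\dots,A_n$ be invariant kernels and $\beta:\Gamma^{n+1}\to X$ a $\Gamma$-equivariant map. For $p\in X$ and $s>0$, put
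$$K(a,a')=\sum\prod_{j=1}^nA_j(a_{j-1},a_j),$$
the sum being over the paths $a=a_0,\dots,a_n=a'$ such that $d(\beta(a_0,\dots,a_n),p)\leq s$. If $X$ has an $s$-partition $\xi$ of mesh at most $\rho$, then
$$\|K\|\leq2\,C(\rho)\,\|A_1\cdots A_n\|_2.$$
\end{lemma}
\begin{proof}
Every path is uniquely of the form $a\omega$, where $a\in\Gamma$ and $\omega$ is a path starting at $1$. Let $w(\omega)$ be the product of the kernels along $\omega$. If $d(a\beta(\omega),p)\leq s$, then $\langle\xi(\beta(\omega)),\xi(a^{-1}p)\rangle\geq1/2$. For states $u,v$ we therefore have
$$\langle u,Kv\rangle\leq2\sum_{\gamma\in\Gamma}\langle k(\gamma),\Phi(\gamma)\rangle,$$
where $k(\gamma)$ and $\Phi(\gamma)$ are the vectors of $\ell^2(I)$ given by
$$k(\gamma)=\sum_{\omega\text{ ending at }\gamma}w(\omega)\,\xi(\beta(\omega)),\qquad\Phi(\gamma)=\sum_au(a)v(a\gamma)\,\xi(a^{-1}p).$$
The triangle inequality gives $\sum_\gamma\|k(\gamma)\|^2\leq\|A_1\cdots A_n\|_2^2$.

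To estimate $\Phi$, put $\varphi_u(h)=\sum_au(a)u(ha)$, and define $\varphi_v$ likewise. Expanding the square over the pairs $(a,ha)$, we get
$$\sum_\gamma\|\Phi(\gamma)\|^2=\sum_h\varphi_v(h)\sum_au(a)u(ha)\langle\xi(a^{-1}p),\xi(a^{-1}h^{-1}p)\rangle.$$
The last inner product is at most $1$, and it vanishes unless $h\in S_p(\rho)$. So the sum is at most $\sum_{h\in S_p(\rho)}\varphi_u(h)\varphi_v(h)$.

Finally, $\sum_hf(h)\varphi_u(h)=\langle f*u,u\rangle$ for all $f\in{\bf C}\Gamma$. By duality, the restriction of $\varphi_u$ to $S_p(\rho)$ has $\ell^2$ norm at most $C(\rho)$, and the same holds for $\varphi_v$. Hence $\sum_\gamma\|\Phi(\gamma)\|^2\leq C(\rho)^2$, and the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\section{The case of CAT(0) spaces.}

We use the following facts from Sturm \cite{Sturm}. For a finitely supported probability measure $\nu$ on $X$, the function $z\mapsto\int d(y,z)^2d\nu(y)$ has a unique minimizer $m$, called the {\it barycenter} of $\nu$. For all $z\in X$,
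\begin{equation}\label{variance}
d(m,z)^2+\int d(y,m)^2d\nu(y)\leq\int d(y,z)^2d\nu(y).
\end{equation}
Moreover, the barycenters of $\sum\alpha_j\delta_{x_j}$ and $\sum\alpha_j\delta_{y_j}$ are at distance at most $\sum\alpha_jd(x_j,y_j)$.

Fix an $R$-kernel $A$ and an integer $b\geq b(2R)$, and assume that $R\geq2^{13}b^4$. Put
$$L=2bR,\qquad\delta=2^{-14}b^{-4},\qquad\varepsilon=\delta^3/b^2.$$
For a state $g$, let
$$V(g)=\min_{z\in X}\sum_ag(a)^2d(ao,z)^2,\qquad\Psi(g)=e(g)+\frac{V(g)}{4L^2}.$$
By Lemma \ref{cut} with $r=2R$, some state has $\Psi\leq1/2$. We fix a state $g$ with
$$\Psi(g)\leq\min\{1/2,\ \inf\Psi+\delta\}.$$
Then $e(g)\leq1/2$, and $V=V(g)$ is at most $2L^2$. Let $W$ be the support of $g$, let $\pi=g^2$, and let $p$ be the barycenter of $\sum\pi(a)\delta_{ao}$.

Consider the continuous time Markov chain on $W$ with rates
$$q(a,a')=A(a,a')g(a')/g(a).$$
It is reversible with respect to $\pi$. Put
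$$q(a)=\sum_{a'}q(a,a'),\qquad\Delta u(a)=\sum_{a'}q(a,a')(u(a)-u(a')).$$
Then $Q=\varepsilon(\varepsilon+\Delta)^{-1}$ is the transition matrix of the chain at an independent exponential time of mean $1/\varepsilon$. Let $m(a)$ be the barycenter of $\sum_{a'}Q(a,a')\delta_{a'o}$, and put
$$V'=\sum_{a,a'}\pi(a)Q(a,a')\,d(m(a),a'o)^2\leq V.$$

The next lemma says that one step of $Q$ recovers almost all the variance. The smoothing in its proof is of the kind used by Mendel and Naor to establish metric Markov cotype \cite{MN}.

\begin{lemma}\label{gap}
We have $V-V'\leq12\delta L^2$.
\end{lemma}
\begin{proof}
There is a map $G:W\to X$ such that, for every $a$, the point $G(a)$ is the barycenter of
$$\frac1{q(a)+\varepsilon}\Big(\varepsilon\delta_{m(a)}+\sum_{a'}q(a,a')\delta_{G(a')}\Big).$$
Indeed, this is the fixed point equation of a strict contraction of $X^W$ with the supremum metric. For $z\in X$ put $u_z(a)=d(G(a),z)^2$. By (\ref{variance}),
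\begin{equation}\label{resolvent}
(\varepsilon+\Delta)u_z(a)+\sum_{a'}q(a,a')d(G(a),G(a'))^2\leq\varepsilon\,d(m(a),z)^2.
\end{equation}
We use this inequality twice. First, take $z=p$ and integrate against $\pi$. The term $\Delta u_p$ has integral zero, and $\sum\pi(a)d(m(a),p)^2\leq V$ by (\ref{variance}). Hence ${\mathcal D}(G)\leq\varepsilon V$.

Second, $(\varepsilon+\Delta)^{-1}$ has nonnegative entries, so (\ref{resolvent}) gives
$$u_z(a)\leq\sum_{a'}Q(a,a')d(m(a'),z)^2$$
for all $a$ and $z$. Take $z=ao$ and integrate against $\pi$. By reversibility,
$$\sum_a\pi(a)d(G(a),ao)^2\leq V'.$$

Let $r=2\delta R$. Since $1\leq r\leq2R$, there is an $r$-partition of mesh at most $br=\delta L$. Apply Lemma \ref{cut} to this partition and to $G$. Bounding $V(g_i)$ by means of a point of $G({\rm supp}\,g_i)$, we get
$$\sum_iw_iV(g_i)\leq\sum_a\pi(a)\big(d(ao,G(a))+\delta L\big)^2\leq(\sqrt{V'}+\delta L)^2\leq V'+4\delta L^2.$$
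Since $\varepsilon=\delta r^2/L^2$, we also have
$$\sum_iw_ie(g_i)\leq e(g)+\frac{\varepsilon V}{2r^2}\leq e(g)+\delta.$$
Therefore
$$e(g)+\frac V{4L^2}-\delta\leq\inf\Psi\leq\sum_iw_i\Psi(g_i)\leq e(g)+\frac{V'}{4L^2}+2\delta,$$
which is the claim.
\end{proof}

\begin{prop}\label{doubling}
If $b\geq b(2R)$ and $R\geq2^{13}b^4$, then
$$C(R)\leq16\exp(2^{73}b^{22})\,C(R/2).$$
\end{prop}
\begin{proof}
Let $n=\lceil\delta^{-2}\rceil$, and let $a_0,\dots,a_n$ be the stationary chain with transition matrix $Q$. We form the inductive means of \cite{Sturm}: put $x_1=a_1o$, and let $x_j$ be the point at fraction $1/j$ of the geodesic from $x_{j-1}$ to $a_jo$. The CAT(0) inequality gives
$$d(x_j,p)^2\leq\frac{j-1}jd(x_{j-1},p)^2+\frac1jd(a_jo,p)^2-\frac{j-1}{j^2}d(x_{j-1},a_jo)^2.$$
Conditioning on $a_0,\dots,a_{j-1}$ and using the definition of $m(a_{j-1})$, we see that ${\bf E}\,d(x_{j-1},a_jo)^2\geq V'$. So the numbers $u_j={\bf E}\,d(x_j,p)^2$ satisfy $u_1=V$ and
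$$ju_j\leq(j-1)u_{j-1}+V-V'+V'/j.$$
Summing over $j$ and applying Lemma \ref{gap}, we obtain
$$u_n\leq12\delta L^2+2L^2\,\frac{1+\log n}n\leq16\delta L^2.$$

The sequence $(a_j)$ is the continuous time chain observed after $n$ independent exponential waiting times. By Markov's inequality, we can fix values $t_1,\dots,t_n$ of these times such that
$$t=\sum_j t_j\leq3n/\varepsilon\leq2^{73}b^{22}$$
and such that ${\bf E}\,d(x_n,p)^2\leq48\delta L^2$ for the chain observed at these fixed times. Put $s=R/2b$, and let $E$ be the event $\{d(x_n,p)\leq s\}$ for this chain. The complement of $E$ has probability at most $48\delta L^2/s^2\leq1/16$. Now
$${\bf E}\,q(a_n)=\langle g,Ag\rangle\geq1/2,\qquad{\bf E}\,q(a_n)^2\leq\|Ag\|^2\leq1,$$
so the Cauchy-Schwarz inequality gives ${\bf E}\big(1_E\,q(a_n)\big)\geq1/4$.

Conjugating $-\Delta$ by $g$ gives the restriction of $A$ to $W$ minus a nonnegative diagonal matrix. By the Lie product formula,
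$$e^{-t_j\Delta}(a,a')\leq g(a)^{-1}e^{t_jA}(a,a')g(a').$$
Let $K$ be the operator of Lemma \ref{ball} for the kernels $e^{t_1A},\dots,e^{t_nA},A$, the center $\beta(a_0,\dots,a_{n+1})=x_n$, and the ball of radius $s$ about $p$. The last inequality gives
$$\langle g,Kg\rangle\geq{\bf E}\big(1_E\,q(a_n)\big)\geq1/4.$$
There is an $s$-partition of mesh at most $bs=R/2$, so Lemma \ref{ball} yields
$$1/4\leq2\,C(R/2)\,\|e^{tA}A\|_2\leq2e^t\,C(R/2)\,\|A\|_2.$$
We conclude by Remark \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $b=b(2R)$. Apply Proposition \ref{doubling} with this $b$ to the radii $R,R/2,R/4,\dots$ as long as they are at least $2^{13}b^4$. This takes at most $\log_2R$ steps. At the remaining radius, $\log C$ is at most $2^{13}c_0b^4$ by (\ref{growth}).
\end{proof}

\section{The case of Hadamard manifolds.}

We begin with a form of the classical two constants theorem. Similar arguments are used for heat kernels by Coulhon and Sikora \cite{CS}.

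\begin{lemma}\label{twoconstants}
Let $F$ be an entire function with $|F|\leq1$ on $\{\Re z\geq0\}$. If $T\geq2t>0$, then
$$\max_{t\leq s\leq2t}|F(s)|\geq|F(T)|^{2T/t}.$$
\end{lemma}
\begin{proof}
We may assume that $F\neq0$, and write the maximum as $e^{-J}$. Put
$$v(z)=\frac1t\int_t^{2t}\log\Big|\frac{z+s}{z-s}\Big|\,ds.$$
This function is continuous on the closed half-plane and harmonic off $[t,2t]$. It vanishes on the imaginary axis and at infinity. The integrand is at most $\log(1+4t/|\Re z-s|)$, so
$$v\leq2\int_0^{1/2}\log(1+4/u)\,du<4.$$
By the maximum principle, $\log|F|+Jv/4\leq0$ on the half-plane. It remains to note that $v(T)\geq2t/T$.
\end{proof}

From now on $X$ is a Hadamard manifold of dimension $k\geq1$. For an $R$-kernel $A$, put
$$Z(t)=e^{-t(1-A)}(1,1)=\|e^{-t(1-A)/2}\|_2^2.$$
Since $1-A$ is a positive operator, $Z$ is nonincreasing.

\begin{prop}\label{heat}
Let $A$ be an $R$-kernel, let $r\geq R\geq1$, and suppose that $X$ has an $r$-partition of mesh at most $\rho$, where $\rho\geq2$. Put $\kappa=R^2/r^2$. Then for all $t>0$,
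$$-\log Z(t)\leq c_1\Big(\kappa t+\frac{\rho\,(\log\rho)^2}{\kappa t}+\log\rho\Big),$$
where $c_1$ depends only on the action of $\Gamma$ on $X$.
\end{prop}
\begin{proof}
In this proof, $c$ denotes constants depending only on the action.

\medskip
{\it A set with a spectral gap.} For a finite nonempty set $W\subset\Gamma$, let $H_W$ be the compression of $1-A$ to $\ell^2(W)$, and let $\lambda(W)\geq0$ be its least eigenvalue. By Lemma \ref{cut} and (\ref{growth}), there is a set $W_0$ with
$$\lambda(W_0)\leq\kappa,\qquad{\rm diam}(W_0o)\leq\rho,\qquad\log\sharp W_0\leq c_0\rho.$$
Put $\theta=\kappa/(c_0\rho)$, and choose a nonempty $W\subset W_0$ minimizing $\lambda(W)+\theta\log\sharp W$. Then $\lambda=\lambda(W)\leq2\kappa$. Let $g\geq0$ be a unit eigenvector of $H_W$ for $\lambda$. By minimality, its support is all of $W$.

Let $u$ be a real eigenvector orthogonal to $g$, with eigenvalue $\lambda'$. It takes both signs, and we may assume that its positive part $u_+$ is supported on at most half of $W$. Since
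$$\langle u_+,H_Wu_+\rangle=\lambda'\|u_+\|^2-\langle u_+,Au_-\rangle\leq\lambda'\|u_+\|^2,$$
minimality gives $\lambda'\geq\lambda+\theta\log2$. So if $H=H_W-\lambda$ and $\Pi$ is the projection onto $g$, then
\begin{equation}\label{mixing}
\|e^{-TH}-\Pi\|\leq2^{-\theta T}\qquad(T\geq0).
\end{equation}

\medskip
{\it Sets surrounding the barycenter.} Let $\pi=g^2$, and let $p$ be the barycenter of $\sum\pi(a)\delta_{ao}$. The vectors $v_a=\exp_p^{-1}(ao)$, for $a\in W$, satisfy $|v_a|\leq\rho$ and $\sum\pi(a)v_a=0$. Divide the ball of radius $\rho$ in $T_pX$ into at most $(c\rho)^k$ pieces of diameter at most $1$. This divides $W$ into classes. Call a class {\it heavy} if its $\pi$-measure is at least
$$\eta=\frac1{2\rho(c\rho)^k}.$$
The other classes have total measure at most $1/(2\rho)$. Hence the $\pi$-average of $v_a$ over the union of the heavy classes has norm at most $1$.

By Carath\'eodory's theorem, this average is a convex combination of $k+1$ vectors $v_a$ from heavy classes, repetitions being allowed. Let $\alpha_0,\dots,\alpha_k$ be the coefficients and $Y_0,\dots,Y_k$ the classes. Then
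$$\Big|\sum_j\alpha_jv_{a_j}\Big|\leq2\qquad\text{for all }(a_0,\dots,a_k)\in Y_0\times\dots\times Y_k.$$
For arbitrary $a_0,\dots,a_k\in\Gamma$, let $\beta(a_0,\dots,a_k)$ be the barycenter of $\sum\alpha_j\delta_{a_jo}$. It minimizes the function $\frac12\sum\alpha_jd(\cdot,a_jo)^2$, whose Hessian is at least the identity. When $a_j\in Y_j$ for all $j$, the gradient of this function at $p$ is $-\sum\alpha_jv_{a_j}$. Therefore
\begin{equation}\label{surround}
d(\beta(a_0,\dots,a_k),p)\leq2\qquad\text{on }Y_0\times\dots\times Y_k.
\end{equation}

\medskip
{\it Visiting these sets before the chain has mixed.} Let $P_j$ be multiplication by the indicator function of $Y_j$, and put
$$F(z)=\langle P_0e^{-zH}P_1e^{-zH}\cdots e^{-zH}P_kg,\,g\rangle.$$
This function is entire, nonnegative on ${\bf R}_+$, and bounded by $1$ on $\{\Re z\geq0\}$. Replacing the $k$ exponentials by $\Pi$ one at a time, we get from (\ref{mixing}) that
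$$F(T)\geq\eta^{k+1}-k2^{-\theta T}.$$
So $F(T)\geq\eta^{k+1}/2$ for $T=2t+c\,\theta^{-1}\log\rho$, with $c$ large enough. By Lemma \ref{twoconstants}, there is $s\in[t,2t]$ such that
$$-\log F(s)\leq c\Big(\log\rho+\frac{\rho\,(\log\rho)^2}{\kappa t}\Big).$$

Let $K$ be the operator of Lemma \ref{ball} for $k$ copies of the kernel $e^{-s(1-A)}$, the center $\beta$, and the ball of radius $2$ about $p$. The entries of $e^{-sH_W}$ are nonnegative and at most those of $e^{-s(1-A)}$. By (\ref{surround}) and Lemma \ref{ball},
$$e^{-ks\lambda}F(s)\leq\langle g,Kg\rangle\leq2\,C(2b(2))\,Z(2ks)^{1/2}\leq c\,Z(t)^{1/2}.$$
Since $ks\lambda\leq4k\kappa t$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifold}]
1) Fix $M\geq1$ such that $c_1/M^2\leq1/4$. Take $r=MR$ and $\rho=r\,b(r)$, so that $c_1\kappa\leq1/4$. Let $t=M'\sqrt\rho\,\log\rho$. If the constant $M'$ is large enough, then $t\geq4$, and Proposition \ref{heat} gives $Z(t)\geq e^{-t/2}$ for every $R$-kernel $A$.

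For $|x|\leq1$ we have $|e^{-t(1-x)/2}-e^{-t/2}|\leq|x|$. The spectral theorem therefore gives
$$Z(t)^{1/2}\leq e^{-t/2}+\|A\|_2.$$
Hence $\|A\|_2\geq e^{-t/4}/2$, and $C(R)\leq4e^{t/4}$ by Remark \ref{reduction}. By Lemma \ref{universal}, $\log\rho=O(\log R)$, which proves the claim.

\medskip
2) The kernel $A(a,a')=\mu(a^{-1}a')/\|\mu\|_*$ is an $R$-kernel for some fixed $R\geq 1$. For large $n$, take
$$t=4n,\qquad r=(n/\log n)^{1/3}.$$
By Lemma \ref{universal} we may take $\rho=O(r^2)$. Proposition \ref{heat} then gives
$$-\log Z(4n)=O\big(n^{1/3}(\log n)^{2/3}\big).$$
For $x\in[-1,1]$ we have $e^{-4n(1-x)}\leq x^{2n}+e^{-2n}$, as one sees by treating $x\geq1/2$ and $x\leq1/2$ separately. By the spectral theorem,
$$\mu^{*2n}(1)\,\|\mu\|_*^{-2n}=A^{2n}(1,1)\geq Z(4n)-e^{-2n}.$$
This proves the estimate for large $n$. Since $\mu^{*2n}(1)>0$ for all $n$, the remaining values are covered by enlarging $c$.
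\end{proof}

\begin{rem}
Localization alone gives $Z(t)\geq e^{-\kappa t}/\sharp W_0$, by comparison with the trace of $e^{-tH_{W_0}}$. Together with Lemma \ref{universal}, this yields only the exponent $1/2$ in part 2). Analytic continuation replaces the cost $\log\sharp W_0$ by its square root, up to a logarithm.
\end{rem}

\section{How to deduce the corollaries.}

\begin{proof}[Proof of Corollary \ref{dimension}]
By hypothesis there are $N$ and $M$ with the following property. For all large $s$, the space $X$ is covered by $N$ families of sets of diameter at most $Ms$, distinct sets in a family being at distance at least $3s$. The open $s$-neighborhoods of these sets satisfy the assumptions of Lemma \ref{covers} with $D=(M+2)s$. This gives $r$-partitions of mesh $O(r)$ for all large $r$, and Lemma \ref{universal} covers the remaining $r\geq1$. So $b$ is bounded, and Theorem \ref{general} applies.

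Homogeneous Hadamard manifolds and Euclidean buildings have finite Nagata dimension, and so do their finite products, by Lang and Schlichenmaier \cite{LS}. This gives the second assertion.
\end{proof}

\begin{rem}
The number $N$ of families may be allowed to depend on $s$. If it grows polynomially, Lemma \ref{covers} gives $b(R)=O(\log R)$, and hence $\log C(R)=O((\log R)^{23})$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{BC}]
In both cases $\log C(R)=o(R)$, by Theorems \ref{general} and \ref{manifold}. Let $A_\Gamma$ be the completion of ${\bf C}\Gamma$ for the norm $f\mapsto\|\,|f|\,\|_*$. By \cite[Theorem 1.6]{MTY}, the condition $\liminf\log C(R)/R=0$ implies that the inclusion $A_\Gamma\to C^*_r(\Gamma)$ induces an isomorphism in K-theory. For a group acting properly and cocompactly on a proper CAT(0) space, the assembly map with values in $K_*(A_\Gamma)$ is an isomorphism by Lafforgue's theorem \cite{Lafforgue2} (see \cite[Theorem 5.1]{MTY}). The Baum-Connes assembly map is the composite of these two isomorphisms.
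\end{proof}

\begin{thebibliography}{99}
\bibitem{Chatterji} I. Chatterji, {\it Property (RD) for cocompact lattices in a finite product of rank one Lie groups with some rank two Lie groups}, Geom. Dedicata 96 (2003).
\bibitem{CTWY} X. Chen, R. Tessera, X. Wang, G. Yu, {\it Metric sparsification and operator norm localization}, Adv. Math. 218 (2008).
\bibitem{CS} T. Coulhon, A. Sikora, {\it Gaussian heat kernel upper bounds via the Phragm\'en-Lindel\"of theorem}, Proc. London Math. Soc. 96 (2008).
\bibitem{Haagerup} U. Haagerup, {\it An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).
\bibitem{Harpe} P. de la Harpe, {\it Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).
\bibitem{Jolissaint} P. Jolissaint, {\it Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).
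\bibitem{Lafforgue} V. Lafforgue, {\it A proof of property (RD) for cocompact lattices of $SL(3,{\bf R})$ and $SL(3,{\bf C})$}, J. Lie Theory 10 (2000).
\bibitem{Lafforgue2} V. Lafforgue, {\it K-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum-Connes}, Invent. Math. 149 (2002).
\bibitem{LS} U. Lang, T. Schlichenmaier, {\it Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).
\bibitem{MTY} Q. Ma, S. Tiwari, G. Yu, {\it Decay rate and the Baum-Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.
\bibitem{MN} M. Mendel, A. Naor, {\it Spectral calculus and Lipschitz extension for barycentric metric spaces}, Anal. Geom. Metr. Spaces 1 (2013).
\bibitem{RRS} J. Ramagge, G. Robertson, T. Steger, {\it A Haagerup inequality for $\tilde A_1\times\tilde A_1$ and $\tilde A_2$ buildings}, Geom. Funct. Anal. 8 (1998).
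\bibitem{Sturm} K.-T. Sturm, {\it Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).
\bibitem{Tessera} R. Tessera, {\it Quantitative property A, Poincar\'e inequalities, $L^p$-compression and $L^p$-distortion for metric measure spaces}, Geom. Dedicata 136 (2008).
\bibitem{Valette} A. Valette, {\it Introduction to the Baum-Connes conjecture}, Birkh\"auser, 2002.
\bibitem{Yu} G. Yu, {\it The coarse Baum-Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).
\bibitem{Iso} {\it Linear isoperimetric inequalities in cocompact Hadamard spaces}, preprint, arXiv:2612.22848.
\end{thebibliography}

\end{document}
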